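\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}^{n+1}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}

\title{A Closing Lemma for Minimal Submanifolds of Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We relate the asymptotic Plateau problem to closed minimal submanifolds. Fix a closed hyperbolic manifold $X$ with cubulated fundamental group, for instance any closed hyperbolic $3$-manifold or any closed arithmetic manifold of simplest type. We show that every closed oriented submanifold of the ideal boundary, in any codimension, is spanned by a local limit of homologically area-minimizing cycles in finite covers of $X$. For hypersurfaces we also treat nonsmooth ideal boundaries, and we show that every nondegenerate local minimizer of the relative entropy is a smooth limit of closed embedded stable minimal hypersurfaces.
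\end{abstract}
\maketitle

\section{Introduction}

We view $\HH$, $n\geq2$, as the open unit ball of $\mathbb{R}^{n+1}$ with the Poincar\'e metric, so that its ideal boundary is $\Sn$. Fix $2\leq k\leq n$ and a closed oriented smooth submanifold $M\subset\Sn$ of dimension $k-1$, not necessarily connected. A locally integral $k$-cycle $\Sigma$ in $\HH$ \emph{spans} $M$ if its support accumulates only on $M$ and if, as a current in $\mathbb{R}^{n+1}$, it has finite mass and boundary $M$. Anderson \cite{And82} proved that every $M$ is spanned by an area-minimizing current. The behavior of these currents near $M$ is studied in \cite{HL87}, \cite{Lin89}, \cite{Ton96} and \cite{JX26a}.

Such a current has infinite area, so its variational theory needs a renormalization; see Graham--Witten \cite{GW99} and Alexakis--Mazzeo \cite{AM10}. For two minimal hypersurfaces with the same ideal boundary that are regular at infinity, Yao \cite{Yao22} showed that the \emph{relative entropy}
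\[
E_{rel}[\Sigma',\Sigma]=\lim_{\epsilon\to0^+}\Big(\Vol(\Sigma'\cap\{y\geq\epsilon\})-\Vol(\Sigma\cap\{y\geq\epsilon\})\Big)
\]
is finite and conformally invariant. Here $y$ is the height in a half-space model. This functional takes the place of area, and its second variation at $\Sigma$ is
\begin{equation}\label{second}
\mathcal{Q}_\Sigma(f)=\int_\Sigma|\nabla f|^2+(n-|A_\Sigma|^2)f^2 .
\end{equation}

In a closed hyperbolic manifold no renormalization is needed, and one minimizes area in homology classes. We ask whether the two theories describe the same objects. For geodesics they do, because closed orbits of the geodesic flow are dense. Gromov \cite{Gro91} proposed to study the space of all minimal subvarieties as a higher-dimensional geodesic flow, and our question is whether its closed leaves are dense.

Labourie \cite{Lab00} proved such a density theorem for surfaces of constant extrinsic curvature in $3$-manifolds. For minimal submanifolds, the approximation results known to us concern limits that are totally geodesic. They begin with the surfaces of Kahn--Markovi\'c \cite{KM12} and include \cite{CMN22}, \cite{Lab22}, \cite{AL25} and, for hypersurfaces, \cite{HJ26}. Anderson \cite{And83} obtained closed minimal hypersurfaces from ideal boundaries that are already invariant under a suitable discrete group. Here we assume no invariance and no closeness to a round sphere.

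Let $X=\Gamma\backslash\HH$ be a closed hyperbolic manifold. We call $X$ \emph{cubulated} if $\Gamma$ acts properly and cocompactly on a CAT(0) cube complex. This holds for all closed hyperbolic $3$-manifolds, and for closed arithmetic manifolds of simplest type in every dimension \cite{BHW11}, \cite{BW12}. A \emph{closed minimizer} is an integral cycle $T$, in a finite cover $\Gamma'\backslash\HH$ of $X$, that has least mass in its integral homology class. We write $\widetilde T$ for its pull-back to $\HH$. Let $\LL_k(X)$ be the set of area-minimizing $k$-cycles $\Sigma$ in $\HH$ for which there are closed minimizers $T_i$ with
\[
\widetilde T_i\to\Sigma\ \text{ as currents},\qquad \|\widetilde T_i\|\to\|\Sigma\|\ \text{ as Radon measures}.
\]
By Allard's theorem, the convergence is smooth near each regular point of $\Sigma$ of multiplicity one.

Our main result holds in every dimension and codimension.

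\begin{thm}\label{main}
Let $X$ be cubulated and let $2\leq k\leq n$. Every closed oriented smooth $(k-1)$-dimensional submanifold $M\subset\Sn$ is spanned by an element of $\LL_k(X)$. In particular, if only one area-minimizing current spans $M$, then it is a limit of closed minimizers.
\end{thm}

For hypersurfaces, no regularity of the ideal boundary is needed. By a neighborhood of a subset of $\Sn$ we mean the part in $\HH$ of a neighborhood in the closed ball.

\begin{thm}\label{rough}
Let $X$ be cubulated and let $\Omega$ be a nonempty proper open subset of $\Sn$. Among the perimeter-minimizing subsets of $\HH$ that contain a neighborhood of $\Omega$ there is a smallest one, $E_\Omega$, and $\partial E_\Omega\in\LL_n(X)$. If $\Omega$ is the interior of its closure, then $\partial E_\Omega$ accumulates exactly on $\partial\Omega$.
\end{thm}

Uniqueness of the area-minimizing hypersurface is a generic property of the ideal boundary \cite{Cos11}. When $n\leq6$, the closed minimizers in Theorem \ref{rough} are smooth embedded hypersurfaces.

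We can also close up hypersurfaces that minimize only locally. Following \cite{Yao22}, a hypersurface $\Sigma$ is \emph{$C^2$-asymptotic} to $M$ if $\Sigma\cup M$ is a compact embedded $C^2$ hypersurface with boundary $M$. It is \emph{strictly stable} if $\mathcal{Q}_\Sigma(f)\geq c\int_\Sigma f^2$ for some $c>0$ and all compactly supported $f$, that is, if it is a nondegenerate local minimum of $E_{rel}$.

\begin{thm}\label{stable}
Let $X$ be cubulated. Let $\Sigma\subset\HH$ be a strictly stable minimal hypersurface that is $C^2$-asymptotic to a smooth $M$. Then there are closed embedded stable minimal hypersurfaces in finite covers of $X$ whose pull-backs converge to $\Sigma$, locally smoothly and with multiplicity one. They are smooth outside a set of dimension at most $n-7$.
\end{thm}

We record two consequences. In the first, \emph{regular} means both $C^3$- and $C^{n,\alpha}$-asymptotic to $M$, the class considered in \cite{Yao22}.

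\begin{cor}\label{cor}
Let $X$ be cubulated.
\begin{enumerate}
\item Let $n\leq6$, and let $\Sigma$ be a regular minimal hypersurface with smooth ideal boundary $M$. If $E_{rel}[\Sigma',\Sigma]>0$ for every other regular minimal hypersurface $\Sigma'$ with ideal boundary $M$, then $\Sigma$, oriented as a boundary, belongs to $\LL_n(X)$.
\item If $n\geq7$, some finite cover of $X$ contains a $5$-dimensional homologically area-minimizing cycle whose support is singular.
\end{enumerate}
\end{cor}

These results have three limits. We do not know whether cubulation can be dropped. If several minimizers span $M$, we do not show that each of them lies in $\LL_k(X)$. Finally, we do not treat unstable minimal submanifolds.

The proof of Theorem \ref{main} has three parts. In Section \ref{sec:fold} we extend a large piece of the cone over $M$ to a cycle invariant under a convex cocompact subgroup of $\Gamma$. We do this by pulling the cone back under a folding map. The folding comes from the reflection trick of Scott \cite{Sco78}, in the form developed by Haglund \cite{Hag08} and Haglund--Wise \cite{HW08}.

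A minimizer homologous to this cycle in a finite cover could lie somewhere else entirely. In Section \ref{sec:cover} we prevent this by building dual cycles that, away from the base point, run only through parts of the cover with very large injectivity radius. The minimizer must meet these cycles, and it has too little area to do so far from the base point. The use of dual cycles goes back to Millson--Raghunathan \cite{MR81}, and the subgroups are combined as in Gitik \cite{Git99}.

We have no control on the total area of the closed minimizers. In Section \ref{sec:limit} we bound their local area by a doubling estimate of Colding--Minicozzi \cite{CM26}, as Jiang--Xie \cite{JX26b} do for confined minimizing currents. Section \ref{sec:hyp} treats hypersurfaces.

\section{Some Preliminaries}

We write $o$ for the origin, $d$ for the hyperbolic distance, $B_r(p)$ for open hyperbolic balls, and $B_r=B_r(o)$. Distances and the mass $\MM$ are hyperbolic unless they are called Euclidean. The letter $C$ denotes constants that depend only on $X$ and $M$. Standard results on currents and varifolds can be found in \cite{Sim83}.

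Let $v_k(r)$ be the volume of a ball of radius $r$ in $\mathbb{H}^k$. If $V$ is a stationary integral $k$-varifold in $B_r(p)$ and $p\in\spt V$, the monotonicity formula \cite{And82} gives
\begin{equation}\label{mono}
\|V\|(B_r(p))\geq v_k(r).
\end{equation}

A subgroup $\Lambda\leq\Gamma$ is \emph{convex cocompact} if the orbit $\Lambda o$ is quasiconvex. In that case, the closed convex hull of any invariant set at bounded distance from $\Lambda o$ has compact quotient. If $\CC$ is a nonempty closed convex $\Lambda$-invariant set, then every compactly supported stationary varifold in $\Lambda\backslash\HH$ lies in $\Lambda\backslash\CC$. Indeed, at a farthest point outside $\CC$ its support would touch a strictly convex equidistant hypersurface from the convex side, which the maximum principle forbids.

For $A\subset\Sn$, let $\widehat A$ be the union of the geodesic rays from $o$ to $A$. Let $U_R(M)$ be the set of points of $\HH$ within Euclidean distance $e^{-R/2}$ of $M$. Let $K(M)$ and $K_R(M)$ be the closed convex hulls of $\widehat M$ and of $\widehat M\cup U_R(M)$. In the Klein model these are Euclidean convex hulls. Hence $K_R(M)$ decreases to $K(M)$ as $R\to\infty$, the set $K(M)$ accumulates only on $M$, and $K_R(M)$ accumulates only within $e^{-R/2}$ of $M$.

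\begin{lem}\label{thin}
For all large $r$, the following hold for $K=K(M)$. They also hold for $K=K_R(M)$ if $R$ is large depending on $r$.
\begin{enumerate}
\item[(a)] The direction from $o$ of any point of $K\cap(\overline B_r\setminus B_{r-1})$ is within spherical distance $Ce^{-2r}$ of $M$.
\item[(b)] If $p\in\widehat M\cap\partial B_{r-2}$, then $K\cap B_6(p)$ lies within $Ce^{-r}$ of the totally geodesic $k$-plane tangent to $\widehat M$ at $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $K_R(M)$ decreases to $K(M)$, it is enough to treat $K(M)$. Use hyperboloid coordinates $(X_0,X')=(\cosh s,\theta\sinh s)$ with $\theta\in\Sn$. There is a constant $a$ such that $\eta\cdot\theta\leq a(1-\xi\cdot\theta)$ whenever $\xi,\theta\in M$ and $\eta$ is a unit vector orthogonal to $\xi$ and to $T_\xi M$. So the inequality
\begin{equation}\label{half}
\eta\cdot X'\leq a(X_0-\xi\cdot X')
\end{equation}
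holds on $\widehat M$. It is linear, so it holds on $K(M)$.

The function $\log(X_0-\xi\cdot X')$ is $1$-Lipschitz and equals $-s$ at $(\cosh s,\xi\sinh s)$. Also, $\sup_\eta\eta\cdot X'$ is the hyperbolic sine of the distance to the plane tangent to $\widehat M$ along the ray to $\xi$. This proves (b).

For (a), take $(\cosh s,\theta\sinh s)\in K(M)$, and let $\xi$ be a point of $M$ nearest to $\theta$. Then $\theta=\xi\cos\varphi+\eta\sin\varphi$ with $\eta$ as above, and $\varphi\to0$ uniformly as $s\to\infty$. By \eqref{half},
\[
\sinh s\,\sin\varphi\leq a\big(e^{-s}+\sinh s\,(1-\cos\varphi)\big).
\]
For small $\varphi$ the last term can be absorbed, and so $\varphi\leq Ce^{-2s}$.
\end{proof}

We write $(x|y)_z=\frac12\big(d(x,z)+d(y,z)-d(x,y)\big)$. The next lemma is standard.

\begin{lem}\label{chain}
For every $\kappa$ there is $c=c(\kappa)$ with the following property. Suppose that $(x_{i-1}|x_{i+1})_{x_i}\leq\kappa$ for $0<i<q$, and that $d(x_i,x_{i+1})\geq c$ for $0<i<q-1$. Then every $x_i$ lies within $c$ of the segment $[x_0,x_q]$.
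\end{lem}

\begin{proof}
Let $\delta$ be the constant in the four-point inequality, and take $c>2\kappa+3\delta$. Induction from the two ends gives $(x_0|x_{i+1})_{x_i}\leq\kappa+\delta$ and $(x_{i-1}|x_q)_{x_i}\leq\kappa+\delta$. One more use of the inequality gives $(x_0|x_q)_{x_i}\leq\kappa+2\delta$. This product differs from $d(x_i,[x_0,x_q])$ by a bounded amount, so the claim follows after increasing $c$.
\end{proof}

Cubulation is used only through the following theorem. A subset of a Coxeter group is \emph{convex} if it contains all geodesics of the standard Cayley graph between its points.

\begin{thm}[Agol \cite{Ago13}; Haglund--Wise {\cite[Sections 3, 4 and 7]{HW08}}]\label{special}
Let $X$ be cubulated. Then every convex cocompact subgroup of $\Gamma$ is an intersection of subgroups of finite index. Moreover, a subgroup of finite index of $\Gamma$ embeds in a finitely generated right-angled Coxeter group $W$, so that it preserves a nonempty convex set $Q\subset W$ and has finitely many orbits on $Q$.
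\end{thm}

We may pass to a finite cover of $X$ and conjugate in $W$. So from now on we assume that $X$ is oriented, that $\Gamma\leq W$ preserves $Q$, and that $1\in Q$. As observed in \cite{Sco78}, the first statement of the theorem has the following consequence. If $\Delta\leq\Gamma$ is convex cocompact and $A\subset\HH$ is $\Delta$-invariant with compact quotient, there is a subgroup $\Gamma'\supset\Delta$ of finite index in $\Gamma$ such that
\begin{equation}\label{scott}
\gamma A\cap A=\emptyset\qquad\text{for all }\gamma\in\Gamma'\setminus\Delta .
\end{equation}

\section{The Existence of Invariant Cycles}\label{sec:fold}

This section is devoted to the following statement, in which $M$ may also be a finite set.

\begin{prop}\label{fold}
Let $M\subset\Sn$ be a closed smooth submanifold of positive codimension. For every large $R$ there are a convex cocompact subgroup $\Lambda\leq\Gamma$, a closed convex $\Lambda$-invariant set $\CC$ with compact quotient, and a smooth map $F:\HH\to\HH$ with $F\circ\lambda=F$ for all $\lambda\in\Lambda$, such that:
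\begin{enumerate}
\item[(a)] $d(o,\lambda o)\geq3R$ for all $\lambda\in\Lambda\setminus\{1\}$;
\item[(b)] $K(M)\cap\overline B_R\subset\CC\subset K_R(M)$;
\item[(c)] $F$ is the identity on $B_R$, it is transverse to $\{o\}$ and to $\widehat M\setminus\{o\}$, and $F^{-1}(\widehat M)\subset\CC$.
\end{enumerate}
\end{prop}

Suppose that $M'$ is an oriented union of components of $M$ whose cone is a cycle. By (c), the set $F^{-1}(\widehat{M'})$, with the pulled-back coorientation, is then a $\Lambda$-invariant locally integral cycle. It lies in $\CC$ and equals $\widehat{M'}$ in $B_R$.

We first work in $W$, and recall some standard facts; see \cite{Hag08}. Let $\mathcal{S}$ be the standard generating set. Each edge $\{w,ws\}$, $s\in\mathcal S$, is inverted by exactly one reflection, $t=wsw^{-1}$. The edges inverted by $t$ form the \emph{wall} of $t$. A wall cuts $W$ into two convex halves, and a geodesic crosses each wall at most once. If the wall of $t$ has edges in both halves of the wall of $v$, then $tv=vt$. The convex hull of a finite set is finite. If $D$ is convex, the nearest point projection $\pi:W\to D$ is well defined and $1$-Lipschitz. Moreover, if $t$ inverts an edge leaving $D$, then $D$ lies in one half of its wall. We call that half $t^+$ and the other $t^-$.

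\begin{lem}\label{coxeter}
Let $D\subset W$ be a finite convex set containing $1$, and let $J\subset D$. Put
\[
\mathcal{W}=\{psp^{-1}:\ p\in J,\ s\in\mathcal S,\ ps\notin D\},\qquad P=\bigcap_{t\in\mathcal W}t^+\supset D .
\]
There are a subgroup $H\leq W$ and a $1$-Lipschitz map $\Phi:W\to P$ such that:
\begin{enumerate}
\item[(a)] $\Phi$ is the identity on $P$, and its fibers are the cosets $Hw$;
\item[(b)] $\Phi^{-1}(D)$ is convex;
\item[(c)] if $\pi(\Phi(w))\in J$, then $\Phi(w)\in J$.
\end{enumerate}
\end{lem}

\begin{proof}
For $x\in P$ and $s\in\mathcal S$, put $x*s=xs$ if $xs\in P$, and $x*s=x$ otherwise. This is an involution of $P$. If $s\neq s'$ commute, the convex set $P$ meets the square $x\langle s,s'\rangle$ in a vertex, an edge or the whole square. In each case $*s$ and $*s'$ commute. So $*$ defines a right action of $W$ on $P$. Let $\Phi(w)=1*w$, and let $H$ be the stabilizer of $1$. The map $\Phi$ is $1$-Lipschitz. A point of $P$ is joined to $1$ by a path in $P$, so (a) holds.

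For (b), write $w=h(w)\Phi(w)$ with $h(w)\in H$. Along an edge $\{w,ws\}$, with $t=\Phi(w)s\Phi(w)^{-1}$, one of two things happens:
\[
\Phi(ws)=\Phi(w)s\ \text{ and }\ h(ws)=h(w),\qquad\text{or}\qquad \Phi(ws)=\Phi(w),\ \ h(ws)=h(w)t\ \text{ and }\ t\in\mathcal W .
\]
In both cases the edge is inverted by $h(w)th(w)^{-1}$.

Let $w_0,\dots,w_l$ be a geodesic with ends in $\Phi^{-1}(D)$, and suppose that $\Phi(w_i)\in D$ but $\Phi(w_{i+1})\notin D$. Let $v$ invert the edge between these two points. This edge lies in $P$, so $v\notin\mathcal W$. Let $j>i$ be the first index with $\Phi(w_{j+1})\in v^+$. Then $h(w_j)$ is the product of $h(w_i)$ with reflections $t\in\mathcal W$, each of which inverts an edge with an end in $v^-$. Each such $t$ also inverts an edge with an end in $J\subset v^+$. Since $t\neq v$, the wall of $t$ has edges in both halves, so $t$ commutes with $v$. Hence $h(w_i)vh(w_i)^{-1}=h(w_j)vh(w_j)^{-1}$, and the geodesic crosses one wall twice. This contradiction proves (b).

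For (c), let $x=\Phi(w)$ and $p=\pi(x)\in J$. If $x\neq p$, the first edge of a geodesic from $p$ to $x$ leaves $D$. Its reflection belongs to $\mathcal W$ and its wall separates $x$ from $D$, which contradicts $x\in P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fold}]
Choose a $\Gamma$-equivariant map $b:Q\to\HH$ with $b(1)=o$. It is a quasi-isometry. Choose a $\Gamma$-equivariant smooth partition of unity $\{\chi_q\}_{q\in Q}$ with $\spt\chi_q\subset B_{c_1}(b(q))$. There is a constant $c_2$ such that, for every $1$-Lipschitz map $\rho:Q\to Q$ and every $x$, the set $\{b(\rho(q)):\chi_q(x)\neq0\}$ has diameter at most $c_2$. Put $c_3=c_1+c_2+1$. These constants do not depend on $R$.

Let $D\subset Q$ be the convex hull of $b^{-1}(B_{3R})$, and let
\[
J=\{p\in D:\ d(b(p),\widehat M)\leq c_3\}.
\]
Apply Lemma \ref{coxeter}, and put $\Lambda=\Gamma\cap H$. The set $Q'=Q\cap\Phi^{-1}(D)$ is convex and $\Lambda$-invariant. Two of its points that have the same image under $\Phi$ and lie in the same $\Gamma$-orbit differ by an element of $\Lambda$. So $\Lambda$ has finitely many orbits on $Q'$. Since $b(Q')$ is quasiconvex, $\Lambda$ is convex cocompact.

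We claim that
\begin{equation}\label{far}
q\in Q\setminus P\quad\Longrightarrow\quad d(o,b(q))\geq3R\ \text{ and }\ \operatorname{dist}_{\rm Eucl}(b(q),M)\leq Ce^{-3R}.
\end{equation}
Indeed, $q\in t^-$ for some $t=psp^{-1}\in\mathcal W$ with $p\in J$ and $ps\notin D$. The point $ps$ lies on a geodesic from $p$ to $q$, so it belongs to $Q$. A geodesic from $ps$ to $q$ stays in $Q\cap t^-$ and therefore misses $D$. Its image under $b$ is a quasigeodesic outside $B_{3R}$. By the Morse lemma, $[b(ps),b(q)]$ misses $B_{3R-C}$, so its Euclidean length is at most $Ce^{-3R}$. Finally, $b(ps)$ lies outside $B_{3R}$ and within distance $C$ of $\widehat M$. This proves \eqref{far}.

If $\lambda\in\Lambda\setminus\{1\}$, then $\Phi(\lambda)=1\neq\lambda$, so $\lambda\in Q\setminus P$. Thus \eqref{far} gives (a). For large $R$ it also gives $\lambda\overline B_R\subset U_R(M)$.

Now let $\rho=\pi\circ\Phi$, and define $F_0(x)$ by normalizing the vector $\sum_q\chi_q(x)\,b(\rho(q))$ in the hyperboloid model. The map $F_0$ is smooth and $\Lambda$-invariant. If $x\in B_{R+2}$, every $q$ in the sum lies in $D$, so $\rho(q)=q$. The translates of $B_{R+2}$ under $\Lambda$ are disjoint. Interpolating along the segments $[x,F_0(x)]$ inside $B_{R+2}$, and extending invariantly, we make the map equal to the identity on $B_{R+1}$. A small invariant perturbation away from $\Lambda\overline B_R$ then gives the transversality in (c). The resulting map $F$ satisfies
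\[
d\big(F(x),b(\rho(q))\big)\leq c_3\qquad\text{whenever }\chi_q(x)\neq0 .
\]

Suppose that $F(x)\in\widehat M$, and pick $q$ with $\chi_q(x)\neq0$. Then $\rho(q)\in J$, so $\Phi(q)\in J$ by Lemma \ref{coxeter}(c). In particular $q\in Q'$, so $F^{-1}(\widehat M)$ lies at bounded distance from $\Lambda o$. If $q\notin P$, then $x\in U_R(M)$ by \eqref{far}. If $q\in P$, then $q\in J$, and $x$ is within $c_1+c_3$ of $\widehat M$. In that case either $x\in B_R$ and $x=F(x)\in\widehat M$, or $x\notin B_R$ and $x\in U_R(M)$.

So $F^{-1}(\widehat M)\subset K_R(M)$. We take $\CC$ to be the closed convex hull of $F^{-1}(\widehat M)\cup\Lambda\big(K(M)\cap\overline B_R\big)$.
\end{proof}

\section{Minimizers in Finite Covers}\label{sec:cover}

Let $M$ be as in Theorem \ref{main}, with components $M_j$. Let $M_j^*\subset\Sn$ be the boundary of a small normal disc of $M_j$. It is a sphere of dimension $n-k$, so the cycles $\widehat{M_j^*}$ and $\widehat M$ have complementary dimensions. Put $M^*=\bigcup_jM_j^*$.

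Fix $R_0$ so that $K_{R_0}(M)$ and $K_{R_0}(M^*)$ have no common accumulation point on $\Sn$. There is then a constant $\kappa$ with
\begin{equation}\label{kappa}
(x|x^*)_o\leq\kappa\qquad\text{for all }x\in K_{R_0}(M),\ x^*\in K_{R_0}(M^*).
\end{equation}
In particular, these two sets meet only inside $\overline B_\kappa$. So if $r>\kappa$ and $T$ is a locally integral $k$-cycle in $B_r$ supported in $K_{R_0}(M)$, the intersection number $\ell_j(T)=T\cdot\widehat{M_j^*}$ is defined. We orient $M^*_j$ so that $\ell_j(\widehat{M_i})=\delta_{ij}$.

\begin{prop}\label{cover}
For every large $R$ there is a closed minimizer $T_R$, in a finite cover of $X$ in which $B_R$ embeds, such that
\[
\spt\widetilde T_R\cap B_R\subset K_R(M)\qquad\text{and}\qquad\ell_j(\widetilde T_R\res B_R)=1\ \text{ for all }j .
\]
\end{prop}

\begin{proof}
Let $c=c(\kappa)$ be given by Lemma \ref{chain}, and assume $R>\max\{R_0,\kappa,c\}$. Proposition \ref{fold}, applied to $M$ and to $M^*$, gives $(\Lambda,\CC,F)$ and $(\Lambda^*,\CC^*,F^*)$. We call $\Lambda\backslash\CC$ the \emph{core}. Let $S$ be the cycle $\Lambda\backslash F^{-1}(\widehat M)$ in the core, and put $m_0=\MM(S)$ and $\widetilde Z_j=(F^*)^{-1}(\widehat{M_j^*})$.

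\emph{Step 1: stationary varifolds of mass at most $m_0$.} Let $V$ be such an integral varifold in a finite cover $\Gamma'\backslash\HH$. Choose $L$ with $v_k(L)>m_0$. By \eqref{mono}, no ball of radius $L$ centered on $\spt V$ is embedded. So every point above $\spt V$ is moved by at most $2L$ by some element of $\Gamma'\setminus\{1\}$.

Let $\iota$ be the injectivity radius of $X$. Every nonempty relatively open and closed subset of $\spt V$ carries a stationary varifold, of mass at least $v_k(\iota)$. So $\spt V$ has finitely many components. Counting disjoint balls of radius $\iota$ shows that each component has diameter at most some $L'$. The constants $L$ and $L'$ do not depend on the cover. Put
\[
N=2L+L'+c+R .
\]

\emph{Step 2: the subgroup.} Only finitely many conjugacy classes of $\Lambda^*$ move some point of $\CC^*$ by at most $2N+2c$. By residual finiteness, there is a normal subgroup $\Lambda^\circ$ of finite index in $\Lambda^*$ with
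\begin{equation}\label{deep}
d(x,\mu x)>2N+2c\qquad\text{for all }x\in\CC^*,\ \mu\in\Lambda^\circ\setminus\{1\}.
\end{equation}
We have $\Lambda\cap\Lambda^\circ=\{1\}$, because $\CC\cap\CC^*\subset\overline B_\kappa$. Let $\Delta$ be the group generated by $\Lambda$ and $\Lambda^\circ$.

Consider a product $g=g_1\cdots g_q$ of nontrivial elements taken alternately from $\Lambda$ and $\Lambda^\circ$. Put $o_i=g_1\cdots g_io$, with $o_0=o$. Consecutive points are at distance at least $3R$, and \eqref{kappa} gives
\[
(o_{i-1}|o_{i+1})_{o_i}=(g_i^{-1}o\,|\,g_{i+1}o)_o\leq\kappa .
\]
By Lemma \ref{chain}, the segment $[o,go]$ lies within $c$ of $\bigcup_i[o_i,o_{i+1}]\subset\Delta(\CC\cup\CC^*)$. The latter set has compact quotient, so $\Delta$ is convex cocompact.

We can lengthen the chain at both ends. Take $x\in\CC^*$ if $g_1\in\Lambda$, and $x\in\CC$ if $g_1\in\Lambda^\circ$. Choose $x'$ by the same rule applied to $g_q$. Lemma \ref{chain} applies to $x,o_0,\dots,o_q,gx'$, so
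\begin{equation}\label{near}
d\big(o_i,[x,gx']\big)\leq c\qquad\text{for }0\leq i\leq q .
\end{equation}
If some $g_i$ lies in $\Lambda^\circ$, then \eqref{deep} and \eqref{near} give $d(x,gx')>2N$. We deduce the following for $\gamma\in\Delta$.
\begin{enumerate}
\item[(i)] If $\gamma\notin\Lambda$, then $d(\CC,\gamma\CC)>2N$.
\item[(ii)] If $\gamma\notin\Lambda^\circ\Lambda$, then $\CC^*\cap\gamma\CC=\emptyset$.
\item[(iii)] If $\gamma\neq1$, $x\in\CC^*$ and $d(x,\gamma x)\leq2L$, then $d(x,\Delta o)\leq2L+c$.
\end{enumerate}
For (i), write $\gamma\in\Lambda g\Lambda$ with $g_1,g_q\in\Lambda^\circ$. For (ii), write $\gamma\in\Lambda^\circ g\Lambda$ with $g_1\in\Lambda$ and $g_q\in\Lambda^\circ$. In (iii), we have $\gamma\notin\Lambda^\circ$ by \eqref{deep}. So $\gamma=\mu g\mu'$ with $\mu,\mu'\in\Lambda^\circ$ and $g_1,g_q\in\Lambda$. By \eqref{near}, $o$ lies within $c$ of the segment $[\mu^{-1}x,g\mu'x]$, whose length is at most $2L$. Hence $d(x,\mu o)\leq2L+c$.

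\emph{Step 3: the cover.} Apply \eqref{scott} to the closed $N$-neighborhood of $\Delta(\CC\cup\CC^*)$, and put $X'=\Gamma'\backslash\HH$. Then (i)--(iii) hold for all $\gamma\in\Gamma'$. By (i), the $N$-neighborhood of the core in $\Lambda\backslash\HH$ embeds in $X'$. By Proposition \ref{fold}(a), so does $B_R$.

Let $Z_j$ be the image in $X'$ of the compact cycle $\Lambda^\circ\backslash\widetilde Z_j$. Let $T$ be any integral $k$-cycle in the core, and let $T_\Lambda$ be its $\Lambda$-invariant lift to $\CC$. Its pull-back from $X'$ is $\widetilde T=\sum_{\gamma\in\Gamma'/\Lambda}\gamma T_\Lambda$, and $\widetilde T=T_\Lambda$ in $B_R$ by (i). By (ii), only the terms with $\gamma\in\Lambda^\circ\Lambda$ can meet $\widetilde Z_j$. These terms form one free orbit of $\Lambda^\circ$. Since $\CC\cap\CC^*\subset B_R$, where $\widetilde Z_j=\widehat{M_j^*}$, the intersection number in $X'$ is
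\begin{equation}\label{inter}
T\cdot Z_j=T_\Lambda\cdot\widetilde Z_j=\ell_j(\widetilde T\res B_R).
\end{equation}
In particular, $S\cdot Z_j=1$.

\emph{Step 4: the minimizer.} Let $T'$ have least mass in the homology class of $S$ in $X'$. It is stationary, and $\MM(T')\leq m_0$. Consider a component of $\spt T'$ that meets some $Z_j$. By Step 1 and (iii), it has a point within $2L+c$ of the image of $o$. So the whole component lies within $2L+c+L'<N$ of the core. It therefore defines a compactly supported stationary varifold in $\Lambda\backslash\HH$, and hence it lies in the core.

Let $T_R$ be the restriction of $T'$ to the union of those components that lie in the core. This is a cycle. It has least mass in its own homology class, because $\MM(T')=\MM(T_R)+\MM(T'-T_R)$. The support of $T'-T_R$ misses every $Z_j$, so $T_R\cdot Z_j=T'\cdot Z_j=S\cdot Z_j=1$. The proposition now follows from \eqref{inter} and $\CC\subset K_R(M)$.
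\end{proof}

\section{The Closing Lemma}\label{sec:limit}

In this section we bound the local mass of $\widetilde T_R$ and prove Theorem \ref{main}. The next lemma is a hyperbolic form of the doubling theorem of \cite{CM26}. We include a proof.

\begin{lem}\label{double}
There are $\tau_0,C_0>0$, depending only on $n$, with the following property. Let $V$ be a stationary $k$-varifold in $B_6(p)$ whose support lies within $\tau_0$ of a totally geodesic $k$-plane $\Pi$ through $p$. Then $\|V\|(B_4(p))\leq C_0\|V\|(B_1(p))$.
\end{lem}

\begin{proof}
Choose hyperboloid coordinates with $X_0=\cosh d(p,\cdot)$ and $\Pi=\{X''=0\}$, where $X''$ denotes the last $n+1-k$ coordinates. For a tangent $k$-plane $P$, let $\nabla^P$ be the projection of the gradient to $P$, and let $\Delta_P$ be the trace of the Hessian on $P$. Put $\theta=|\nabla^PX''|^2$. Each coordinate satisfies $\nabla^2X_i=X_i\,g$, so
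\[
\Delta_PX_0=kX_0,\qquad\Delta_P|X''|^2\geq2\theta .
\]
At a point of $\Pi\setminus\{p\}$, the equation $\theta=0$ forces $P=T\Pi$, and then $\nabla^PX_0\neq0$. By compactness, there is $a>0$ such that $|\nabla^PX_0|^2+\theta\geq2a$ for all planes $P$ at points of $B_6(p)\setminus B_1(p)$ within $\tau_0$ of $\Pi$, provided $\tau_0$ is small.

Let $\beta=k\cosh6+1$ and $f=X_0-\frac{\beta}{2a}|X''|^2$. Then $\Delta_Pf\leq\beta-1-\beta\theta/a$. After decreasing $\tau_0$, we have $X_0-1\leq f\leq X_0$ on $\spt V$. Consider the points of $\spt V$ outside $B_1(p)$. If $\theta\geq a$, then $\Delta_Pf\leq-1$. If $\theta<a$, then $|\nabla^PX_0|^2\geq a$, and so $|\nabla^Pf|^2\geq a/4$ when $\tau_0$ is small. In both cases,
\[
\Delta_Pf\leq A|\nabla^Pf|^2-1,\qquad A=4\beta/a .
\]

Take $\psi(t)=(\cosh5-t)_+^{q+1}$ with $q\geq\max\{2,A\cosh5\}$. Then $\psi'\leq0$ and $\psi''\geq A|\psi'|$ for $t\geq0$. So on $\spt V\setminus B_1(p)$,
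\[
\Delta_P\psi(f)=\psi''|\nabla^Pf|^2+\psi'\Delta_Pf\geq|\psi'(f)| .
\]
The right side is at least $1$ in $B_4(p)$. In $B_1(p)$, the function $\Delta_P\psi(f)$ is bounded below by a constant. Finally, $\psi(f)$ vanishes on $\spt V$ near $\partial B_6(p)$, so stationarity gives $\int\Delta_P\psi(f)\,dV=0$. The lemma follows.
\end{proof}

\begin{lem}\label{mass}
For all large $r$, and all $R$ that are large depending on $r$,
\begin{equation}\label{bound}
\|\widetilde T_R\|(B_r)\leq Ce^{(k-1)r}.
\end{equation}
Moreover, there are $s\in(r-1,r)$ and an integral $k$-current $G$ in $\partial B_s$ with
\begin{equation}\label{cone}
\partial(\widetilde T_R\res B_s)=\partial(\widehat M\res B_s+G),\qquad\MM(G)\leq Ce^{(k-2)r}.
\end{equation}
\end{lem}

\begin{proof}
Put $m(r)=\|\widetilde T_R\|(B_r)$, which is finite. Since $B_R$ embeds in the cover, $\widetilde T_R$ is area-minimizing in $B_R$.

Let $\{p_i\}$ be a maximal $1$-separated subset of $\widehat M\cap\partial B_{r-2}$. The balls $B_1(p_i)$ lie in $B_{r-1}$ and have bounded overlap. By Lemma \ref{thin}(a), the balls $B_4(p_i)$ cover the support of $\widetilde T_R$ in $B_r\setminus B_{r-1}$. By Lemma \ref{thin}(b), Lemma \ref{double} applies at every $p_i$. Summing over $i$ gives
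\begin{equation}\label{dbl}
m(r)\leq C\,m(r-1).
\end{equation}

Choose $s\in(r-1,r)$ so that $\sigma=\partial(\widetilde T_R\res B_s)$ is an integral cycle with $\MM(\sigma)\leq m(r)$. By Lemma \ref{thin}(a), $\sigma$ lies within distance $Ce^{-r}$ of $\widehat M\cap\partial B_s$ in the sphere $\partial B_s$. Project $\sigma$ to $\widehat M\cap\partial B_s$ along shortest arcs of this sphere. The constancy theorem and the homotopy formula give integers $a_j$ and a current $G$ with
\[
\sigma=\partial\Big(\sum_ja_j\widehat{M_j}\res B_s+G\Big),\qquad\MM(G)\leq Ce^{-r}m(r).
\]
The current $G$ lies in the same thin tube, so it misses $\widehat{M^*}$. The compactly supported cycle $\widetilde T_R\res B_s-\sum_ja_j\widehat{M_j}\res B_s-G$ has intersection number zero with each $\widehat{M_j^*}$. Hence $a_j=\ell_j(\widetilde T_R\res B_R)=1$.

Comparing $\widetilde T_R\res B_s$ with $\widehat M\res B_s+G$, we obtain
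\[
m(r-1)\leq m(s)\leq Ce^{(k-1)r}+Ce^{-r}m(r).
\]
Together with \eqref{dbl}, this gives $m(r)\leq Ce^{(k-1)r}+Ce^{-r}m(r)$. For large $r$ the last term can be absorbed. This proves \eqref{bound}, and \eqref{cone} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{bound} and the compactness theorem for area-minimizing currents, there is a sequence $R_i\to\infty$ such that $\widetilde T_{R_i}$ converges, as currents and as measures, to an area-minimizing cycle $\Sigma$. Thus $\Sigma\in\LL_k(X)$. Its support lies in $K(M)$, so it accumulates only on $M$.

On $B_r\setminus B_{r-1}$, Euclidean $k$-dimensional mass is comparable to $e^{-kr}$ times hyperbolic mass. The bound \eqref{bound} passes to $\Sigma$, so $\Sigma$ has finite Euclidean mass.

Let $\omega$ be a smooth $(k-1)$-form on $\mathbb{R}^{n+1}$. Let $\zeta_r$ be a cut-off function with values in $[0,1]$ that equals $1$ on $B_{r-1}$ and is supported in $B_r$. For large $i$, the Euclidean masses of $G$, of $\widehat M$ outside $B_s$, and of $\widetilde T_{R_i}$ in $B_r\setminus B_{r-1}$ are at most $Ce^{-r}$. So \eqref{cone} gives
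\[
\Big|\widetilde T_{R_i}(\zeta_r\,d\omega)-\int_M\omega\Big|\leq C_\omega e^{-r}.
\]
Letting $i\to\infty$ and then $r\to\infty$, we get $\Sigma(d\omega)=\int_M\omega$. Hence $\Sigma$ spans $M$.
\end{proof}

\section{Minimal Hypersurfaces}\label{sec:hyp}

In this section sets are identified up to null sets, and $\partial E$ denotes both the boundary current of $E$ and its support.

\begin{proof}[Proof of Theorem \ref{rough}]
Suppose first that $\Omega$ has smooth boundary $M$, and let $\Sigma$ be the current constructed above. The cycle $\Sigma-\widehat M$ in $\mathbb{R}^{n+1}$ bounds a compactly supported integer-valued $BV$ function. This function vanishes outside the closure of $K(M)$, because that closure is star-shaped and so has connected complement. Hence $\Sigma$ is the boundary of an integer-valued function $u$ that equals the indicator function of $\widehat\Omega$ outside $K(M)$. The sets $\{u\geq j\}$ and their complements are perimeter-minimizing.

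A perimeter-minimizing set $E\subset K(M)$ is empty. Indeed, comparison with $E\setminus B_s$ and Lemma \ref{thin}(a) give
\[
\Per(E;B_s)\leq\mathcal H^n(K(M)\cap\partial B_s)\leq Ce^{(n-2)s}
\]
for almost every large $s$. If $E$ were nonempty, \eqref{mono} would give growth of order at least $e^{(n-1)s}$. Applying this to $\{u\geq2\}$ and $\{u<0\}$, we find that $\Sigma=\partial E$ for a perimeter-minimizing set $E$ that agrees with $\widehat\Omega$ outside $K(M)$.

Now let $\Omega$ be general. Exhaust it by smooth open sets $\Omega_j\Subset\Omega_{j+1}$, and let $E_j$ be the sets just obtained. We claim that $E_j\subset E'$ whenever $E'$ is perimeter-minimizing and contains a neighborhood of $\overline\Omega_j$.

The set $E_j\setminus E'$ is bounded, and in any large ball
\[
\Per(E_j\cap E')+\Per(E_j\cup E')\leq\Per(E_j)+\Per(E').
\]
So $E_j\cap E'$ is also perimeter-minimizing, and it agrees with $E_j$ outside a compact set. The boundary of either set is analytic outside a set of codimension at least seven. Each component of its regular part is therefore stationary, and hence unbounded. By unique continuation the two boundaries coincide. So $E_j\cap E'=E_j$, as claimed.

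It follows that the sets $E_j$ increase. Their union $E_\Omega$ is perimeter-minimizing and contains a neighborhood of $\Omega$. By the claim, it lies in every other set with these two properties. The currents $\partial E_j\in\LL_n(X)$ converge to $\partial E_\Omega$ together with their mass measures. A diagonal argument gives $\partial E_\Omega\in\LL_n(X)$.

Finally, let $\xi\in\Sn\setminus\overline\Omega$. The complement of a small half-space at $\xi$ is perimeter-minimizing and contains a neighborhood of $\Omega$, so $E_\Omega$ misses a neighborhood of $\xi$. Thus $\partial E_\Omega$ accumulates only on $\partial\Omega$. If $\Omega$ is the interior of its closure, every neighborhood of a point of $\partial\Omega$ meets both $E_\Omega$ and its complement in sets of positive measure. This gives the last statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
\emph{Step 1: barriers.} The hypersurface $\Sigma$ lies in $K(M)$ and meets $\Sn$ orthogonally. Hence $|A_\Sigma|\to0$ at infinity, and $\Sigma$ has bounded geometry and a tubular neighborhood of uniform width. It bounds an open set $E_\Sigma$ that agrees with $\widehat\Omega$ outside $K(M)$, where $\Omega\subset\Sn$ has boundary $M$. Let $\nu$ be the outer unit normal of $E_\Sigma$, and let $\mathcal J=\Delta_\Sigma+|A_\Sigma|^2-n$.

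Choose a smooth compactly supported $\chi\geq0$ with $n-|A_\Sigma|^2+\chi\geq1$. The form \eqref{second} is coercive on $H^1(\Sigma)$, so the equation $-\mathcal Jv=\chi$ has a solution $v\in H^1(\Sigma)$. Testing with its negative part shows that $v\geq0$. By elliptic estimates, $v$ is bounded with all derivatives. The function $\phi=1+v$ satisfies $\phi\geq1$ and $\mathcal J\phi\leq-1$.

For small $t_0$, the normal graphs of $t\phi$ with $|t|\leq t_0$ foliate a neighborhood of $\Sigma$. Extend $\nu$ as the unit normal of the leaves. Then $\dv\nu=-t\mathcal J\phi+O(t^2)$, so after decreasing $t_0$,
\begin{equation}\label{sign}
t\,\dv\nu>0\qquad\text{for }0<|t|\leq t_0 .
\end{equation}
Extend $t$ by $\pm t_0$ to a continuous function on $\HH$, so that $E_\Sigma=\{t<0\}$. The distance from $\widehat M$ to $\Sigma$ tends to zero at infinity. By Lemma \ref{thin}(a), $t$ tends to zero at infinity along $K(M)$. Fix $r$ with $|t|<t_0/4$ on $K(M)\setminus B_r$.

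\emph{Step 2: an obstacle problem.} For large $R$, take $(\Lambda,\CC,F)$ from Proposition \ref{fold}. The ball $B_R$ embeds in $Y=\Lambda\backslash\HH$. The set $E_0=\Lambda\backslash F^{-1}(\widehat\Omega)$ has finite perimeter, and its boundary lies in the core $\Lambda\backslash\CC$. By Proposition \ref{fold}(b) and (c), it agrees with $E_\Sigma$ in $B_R\setminus\CC$. Consider the sets $E\subset Y$ that agree with $E_0$ outside a compact set and satisfy
\[
\{t\leq-t_0/2\}\subset E\subset\{t<t_0/2\}\qquad\text{in }B_{r+1}.
\]
This class is nonempty. Replacing $E$ by $E_0$ outside the core preserves the class. It also replaces $\partial E$ by its push-forward under the nearest point retraction to the core, so it does not increase perimeter. Hence the class contains a set $E_R$ of least perimeter that agrees with $E_0$ outside the core.

\emph{Step 3: the obstacle is not touched.} Let $0<\tau\leq t_0/4$, and choose $r'\geq r$ with $|t|<\tau$ on $K(M)\setminus B_{r'}$. Since $\CC\subset K_R(M)$, for large $R$ we have
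\[
|t|<t_0/4\ \text{ on }\ \CC\cap(B_{r'+2}\setminus B_r),\qquad|t|<\tau\ \text{ on }\ \CC\cap(B_{r'+2}\setminus B_{r'}).
\]
Put $G=E_R\cap\{t>\tau\}\cap B_{r'+2}$. In $B_R\setminus\CC$ we have $E_R=E_\Sigma$, so $G\subset\CC$. By the two bounds and the constraint, $G\subset B_{r'}\cap\{t\leq t_0/2\}$. The divergence theorem gives
\[
\Per(E_R\setminus G)\leq\Per(E_R)-\int_G\dv\nu .
\]
The set $E_R\setminus G$ belongs to our class, so $G$ is null by \eqref{sign}. The same argument applies to the complement of $E_R$. Thus, for large $R$,
\begin{equation}\label{trap}
\{t<-\tau\}\subset E_R\subset\{t\leq\tau\}\qquad\text{in }B_{r'+2}.
\end{equation}

Taking $\tau=t_0/4$ shows that $\partial E_R$ stays at a distance from the obstacle that is bounded below independently of $R$. So $E_R$ minimizes perimeter under all changes in a fixed neighborhood of $\partial E_R$. In particular, $\partial E_R$ is a closed embedded stable minimal hypersurface, smooth outside a set of dimension at most $n-7$.

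Letting $\tau\to0$ and $r'\to\infty$ in \eqref{trap}, we see that the pull-backs of $E_R$ converge to $E_\Sigma$ in $L^1_{loc}$. They are perimeter-minimizing in balls of a fixed radius, so their boundaries converge to $\Sigma$ locally smoothly and with multiplicity one. Finally, by \eqref{scott}, the $R$-neighborhood of the core embeds in a finite cover of $X$. The pull-back of $\partial E_R$ from this cover agrees in $B_R$ with its pull-back from $Y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) The hypersurface $\Sigma$ bounds a set whose trace at infinity is a domain $\Omega$ with $\partial\Omega=M$. The first part of the proof of Theorem \ref{rough} gives an area-minimizing boundary $\Sigma'\in\LL_n(X)$ for the same $\Omega$. It is smooth because $n\leq6$, and it is regular by \cite{HL87}, \cite{Lin89} and \cite{Ton96}. By \cite[Lemma 3.4]{Yao22}, near $M$ it is a graph over $\Sigma$ of Euclidean height $O(y^{n+1})$. So the part of $\{y=\epsilon\}$ between $\Sigma$ and $\Sigma'$ has hyperbolic area $O(\epsilon)$. Since $\Sigma'$ is area-minimizing,
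\[
\Vol(\Sigma'\cap\{y\geq\epsilon\})\leq\Vol(\Sigma\cap\{y\geq\epsilon\})+O(\epsilon).
\]
Hence $E_{rel}[\Sigma',\Sigma]\leq0$, which forces $\Sigma'=\Sigma$.

(2) Let $M\subset\mathbb{S}^7\subset\Sn$ be the Veronese embedding of $\mathbb{CP}^2$, and let $\Sigma=\lim\widetilde T_i$ be given by Theorem \ref{main}. By \cite[Theorem 1.2]{JX26a}, an area-minimizing current that spans $M$ is, near $M$, a $C^{1,\alpha}$ submanifold with boundary $M$ that meets $\Sn$ orthogonally. It has multiplicity one there. So for large $r$, $\Sigma$ meets $\partial B_r$ transversally in a copy of $\mathbb{CP}^2$. By Allard's theorem, the same holds for $\widetilde T_i$ when $i$ is large. Since $\mathbb{CP}^2$ has odd Euler characteristic, it bounds no compact manifold. Therefore $\spt\widetilde T_i$ has a singular point in $B_r$.
\end{proof}

\end{document}
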